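\documentclass[oneside,english]{amsart}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Loc}{\mathcal{L}}
\newcommand{\Pv}{\mathcal{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\U}{\mathbf{U}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\af}{\mathfrak{a}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Sing}{SS}
\DeclareMathOperator{\hh}{hh}

\begin{document}

\title[Injectivity and image of the cycle map]{Injectivity of the cycle map for symplectic resolutions, and its image for quiver varieties}
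\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the cycle map on finite dimensional modules over quantized symplectic resolutions. We prove that it is injective for every conical resolution, as announced by Baranovsky and Ginzburg; this extends Dodd's theorem for finite $W$-algebras. We then determine its image for every quiver without loops and every quantization parameter. This proves a conjecture of Bezrukavnikov and Losev, previously known in finite and affine type.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The problem of counting the simple finite dimensional modules of a quantized symplectic singularity has been much studied in the last fifteen years. The model case is that of the finite $W$-algebras. Etingof and Schedler \cite{ES} bounded the number of such modules with a given central character by the number of components of a Springer fibre. Dodd \cite{Do} explained this bound: at a regular integral central character, the characteristic cycle embeds the Grothendieck group, equivariantly for the Weyl group, into the top homology of the Springer fibre. The image was computed by Losev and Ostrik \cite{LO} in the integral case, and by Bezrukavnikov and Losev \cite{BL2} in general. The cycle map and its equivariance were carried over to all conical symplectic resolutions in \cite{BPW}. For Nakajima's quiver varieties, however, the image has remained conjectural outside finite and affine type. The purpose of this paper is to determine it for all quivers.

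Let $\rho:X\to\Spec\C[X]$ be a conical symplectic resolution with central fibre $\B=\rho^{-1}(0)$. Let $\A$ be a quantization of $X$, with algebra of global sections $A$. The coherent $\A$-modules supported on $\B$ form a category $mod_\B(\A)$, and taking characteristic cycles gives a map
\[
cc:K_\C(mod_\B(\A))\to H_{top}(\B).
\]
(The definitions are recalled below.) When $A$ has finite global dimension, derived localization identifies the source with the Grothendieck group of finite dimensional $A$-modules; see \cite{MN} and \cite[\S1.4]{BL1}.

Now let $Q$ be a finite quiver without loops, with vertex set $I$ and Kac-Moody algebra $\g(Q)$. To $v,w\in\Z_{\ge0}^I$ and a generic stability condition $\theta$ one attaches a quiver variety $X$, and to each $\lambda\in\C^I$ a quantization $\A^\theta_\lambda(v)$. By Nakajima's theorem \cite{Na}, $H_{top}(\B)$ is the weight space $L_\omega[\nu]$ of the irreducible $\g(Q)$-module of highest weight $\omega=\sum w_i\omega_i$, where $\nu=\omega-\sum v_i\alpha_i$. Let $\af\subseteq\g(Q)$ be generated by the Cartan subalgebra and the root spaces of the \emph{real} roots $\beta$ with $\lambda\cdot\beta\in\Z$. Let $L_\omega^\af$ be the $\af$-submodule of $L_\omega$ generated by the extremal weight spaces, i.e., those whose weight is Weyl conjugate to $\omega$. Our main result is the following.

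\begin{thm}\label{main}
a) The map $cc$ is injective for every conical symplectic resolution and every quantization.

b) For every finite quiver without loops, all $v,w,\lambda$, and all generic $\theta$, the cycle map is an isomorphism
\[
cc:K_\C(mod_\B(\A^\theta_\lambda(v)))\xrightarrow{\ \sim\ }L_\omega^\af[\nu].
\]
In particular, if the algebra of global sections has finite global dimension, then it has exactly $\dim L_\omega^\af[\nu]$ simple finite dimensional modules.
\end{thm}

The description of the image in b) is Conjecture 1.1 of \cite{BL1}, which extends a conjecture of Etingof on symplectic reflection algebras. Bezrukavnikov and Losev proved that the image always contains $L^\af_\omega[\nu]$, and we shall use this. They proved equality in finite type, and in the affine case $v=n\delta$, $w=\epsilon_0$. Losev \cite{Lo} treated all affine quivers. The new content of b) is the upper bound for wild quivers.

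For a Slodowy variety, part a) together with the localization theorem of \cite{DK} gives Dodd's injectivity theorem, with no integrality assumption. The statement of a) is not new: it is attributed in \cite{BL1} to unpublished work of Baranovsky and Ginzburg. We know of no published proof, and the count in b) depends on it, so we give one. It uses the Hochschild classes of Kashiwara and Schapira \cite{KS2}, which were applied to symplectic resolutions in \cite[\S6.2]{BPW}.

The known cases of b) rest on an analysis of wall-crossing functors. We shall instead treat the framing as one more vertex, and consider all dimension vectors at once. The cycles of twisted equivariant $D$-modules with nilpotent singular support then form a Hopf subalgebra of $U(\n)$, where $\n$ is the positive part of the Kac-Moody algebra. We show that when the dimension vector is an imaginary root, a simple module of this kind cannot be semistable for both $\theta$ and $-\theta$. This forces the Hopf subalgebra to be generated by real root vectors. The comparison of $\theta$ with $-\theta$ is suggested by the long wall-crossing functor of \cite{BL1}.

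Two questions are not settled here. We do not describe the image for a general resolution. Also, when $A$ has infinite global dimension, Theorem \ref{main} counts the simple objects of $mod_\B(\A)$, but we do not count the finite dimensional $A$-modules.

\section{Quantized Symplectic Resolutions}

We follow \cite{BPW}. A conical symplectic resolution is a smooth connected symplectic variety $X$ of dimension $2n$, with a $\C^*$-action scaling the symplectic form with weight $m>0$, such that $\C[X]$ is positively graded and $\rho$ is projective and birational. The fibre $\B$ is projective of dimension at most $n$. We write $H_{top}(\B)=H_{2n}(\B,\C)$. It has a basis given by the $n$-dimensional components of $\B$.

A quantization is a $\C^*$-equivariant deformation quantization of $\mathcal O_X$ over $\C[[h]]$, where $h$ has weight $m$. We adjoin $\hbar=h^{1/m}$, call the resulting sheaf $\A_\hbar$, and put $\A=\A_\hbar[\hbar^{-1}]$. By a coherent $\A$-module we mean an equivariant module $M$ which has a coherent equivariant $\A_\hbar$-lattice $M_\hbar$. We write $\gr M=M_\hbar/\hbar M_\hbar$. We let $\Gamma(M)$ be the space of invariant global sections, and $A=\Gamma(\A)$. This set-up is equivalent to that of the filtered sheaves in \cite{BL1}.

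For $M\in mod_\B(\A)$, the class $cc(M)$ is the $n$-dimensional cycle of $\gr M$. It is independent of the lattice and additive in exact sequences. By Gabber's theorem it is nonzero when $M\neq0$, so $mod_\B(\A)$ has finite length.

We need one fact from \cite[\S5]{BPW}. For a line bundle $\mathcal O(1)$ on $X$, tensoring with a quantization of $\mathcal O(l)$ is an equivalence from coherent $\A$-modules to coherent modules over another quantization, and it replaces $\gr M$ by $\gr M\otimes\mathcal O(l)$. If $\mathcal O(1)$ is ample and $l\gg0$, then for the new quantization $\Gamma$ is an equivalence onto the finitely generated modules over its global sections.

\section{The Cycle Map}

In this section we prove Theorem \ref{main}a), by showing that the cycle of a module determines its character. We work in the analytic topology, as in \cite[\S6.2]{BPW}. For modules supported on $\B$ this does not change cohomology, by GAGA applied modulo powers of $\hbar$.

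\subsection{Hochschild Classes}

Put $\KK=\C((\hbar))$. Let $Y$ be a complex manifold with a DQ-algebra over $\C[[\hbar]]$ in the sense of \cite{KS2}; the commutative algebra $\mathcal O_Y[[\hbar]]$ is allowed. Its Hochschild complex is $R\mathcal Hom(\omega^{-1},\mathcal C)$, where $\mathcal C$ is the diagonal bimodule and $\omega^{-1}$ is the inverse dualizing complex. Let $\HH_Y$ be the result of tensoring this complex with $\KK$. We use the following results of \cite{KS2}.

(H1) (\S4.1) A bounded coherent complex $N$ supported on a closed set $S$ has a class $\hh(N)\in H^0_S(Y,\HH_Y)$. It is the composite of canonical morphisms $\omega^{-1}\to N\boxtimes N^\vee\to\mathcal C$. It commutes with restriction to open sets and is additive in triangles. When $Y$ is a point, it is the Euler characteristic.

(H2) (Proposition 4.2.1 and Theorem 4.3.5) Let $\mathcal K$ be a coherent kernel from $Y$ to $Y'$. Suppose that $\Supp\mathcal K\cap(Y'\times S)$ is proper over $Y'$, with image $S'$. Then there is a $\KK$-linear map
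\[
\Phi_{\mathcal K}:H^0_S(Y,\HH_Y)\to H^0_{S'}(Y',\HH_{Y'})
\]
such that $\Phi_{\mathcal K}(\hh(N))=\hh(\mathcal K\circ N)$ for all $N$ supported on $S$. In \cite{KS2} this is stated before inverting $\hbar$. The map is induced by a morphism of complexes of sheaves, which we tensor with $\KK$.

(H3) (\S6.3) For $(X,\A_\hbar)$ we have $\HH_X\cong\KK_X[2n]$. This is proved there over $\C((h))$, and follows by extension of scalars.

\begin{lem}\label{hhzero}
Let $M_1,\dots,M_r\in mod_\B(\A)$, and let $n_j$ be integers with $\sum n_j\,cc(M_j)=0$. Then $\sum n_j\hh(M_{j,\hbar})=0$ in $H^0_\B(X,\HH_X)$.
\end{lem}

\begin{proof}
By (H3) this group is $H_{2n}(\B,\KK)$. So it is enough to check the vanishing near a general point $p$ of each $n$-dimensional component $C$. Choose a Darboux neighbourhood $U$ of $p$ on which the quantization is standard and $U\cap\B$ is smooth and connected. After shrinking $U$, there are commuting Darboux coordinates $y_1,\dots,y_n$ whose zero locus meets $U\cap\B$ only at $p$, transversally.

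The right module $\mathcal K=\A_\hbar/\sum y_i\A_\hbar$ is a kernel from $U$ to a point. Modulo $\hbar$, the complex $\mathcal K\circ M_{j,\hbar}$ is the Koszul complex of the $y_i$ on $\gr M_j$. Its Euler characteristic is the multiplicity $m_j$ of $C$ in $cc(M_j)$. Thus $\Phi_{\mathcal K}$ is a functional on the one dimensional space $H^0_{U\cap\B}(U,\HH_X)$ which takes $\hh(M_{j,\hbar})$ to $m_j$. If all $m_j$ are zero, then all $M_j$ vanish near $p$. Otherwise $\Phi_{\mathcal K}$ is injective, and we conclude from $\sum n_jm_j=0$.
\end{proof}

\subsection{Injectivity}

\begin{proof}[Proof of Theorem \ref{main}a)]
Let $M_1,\dots,M_r$ be pairwise non-isomorphic simple objects with $\sum n_j\,cc(M_j)=0$, where $n_j\in\Z$. Twist by a large power of an ample line bundle. This preserves cycles, and lets us assume that $\Gamma$ is an equivalence and that $H^{>0}(X,\gr M_j)=0$. Then the $V_j=\Gamma(M_j)$ are pairwise non-isomorphic simple finite dimensional $A$-modules. Moreover $R\Gamma(X,M_{j,\hbar})$ is a free $\C[[\hbar]]$-module $W_j$ in degree zero, and it is a lattice in $V_j((\hbar))$.

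Fix $a\in A$, and choose $d\geq1$ so that $\tilde a=\hbar^da$ is a section of $\hbar\A_\hbar$. Give the line $\C$, with coordinate $s$, the algebra $\mathcal O[[\hbar]]$. Let $\mathcal K$ be the kernel from $X$ to $\C$ given by the cone of left multiplication by $s-\tilde a$ on the DQ-algebra of $\C\times X$. It is supported on $\{0\}\times X$. By the K\"unneth formula, which can be checked modulo $\hbar$, the complex $\mathcal K\circ M_{j,\hbar}$ is the cone of $s-\tilde a$ on $\mathcal O[[\hbar]]\otimes W_j$.

Let $V_j^c$ be the generalized $c$-eigenspace of $a$. Intersecting an $a$-stable full flag of $V_j$, extended to $V_j((\hbar))$, with $W_j$, we see that $\mathcal K\circ M_{j,\hbar}$ is an iterated extension of the modules $N_c=\mathcal O[[\hbar]]/(s-\hbar^dc)$. Here $N_c$ occurs $\dim V_j^c$ times. Applying $\Phi_{\mathcal K}$ to Lemma \ref{hhzero} gives
\begin{equation}\label{eigen}
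\sum_c\Big(\sum_jn_j\dim V_j^c\Big)\hh(N_c)=0\quad\text{in }H^0_{\{0\}}(\C,\HH_\C).
\end{equation}

Since $\mathcal O[[\hbar]]$ is commutative, this group is a $\KK[s]$-module, with $s$ acting through the first factor of $\C\times\C$. The class $\hh(N_c)$ factors through $N_c\boxtimes N_c^\vee$, so it is killed by $s-\hbar^dc$. It is nonzero, because (H2), for the kernel $\mathcal O[[\hbar]]$ from $\C$ to a point, takes it to $1$. So the $\hh(N_c)$ are eigenvectors of $s$ with distinct eigenvalues, and every coefficient in \eqref{eigen} vanishes. Hence $\sum n_j\operatorname{tr}(a,V_j)=0$ for all $a\in A$. The characters of the $V_j$ are linearly independent, so all $n_j$ are zero.
\end{proof}

\section{Sheaves On Quiver Representations}

In sections 4, 5 and 6, $Q$ is any finite quiver without loops, and there is no framing.

\subsection{Constructible Functions}

For $v\in\Z_{\geq0}^I$, let $E_v$ be the space of representations of $Q$ of dimension $v$, and let $G_v=\prod GL(v_i)$. The symmetric Tits form satisfies $(v,v)=2\dim G_v-2\dim E_v$. Let $\n$ be the positive part of $\g(Q)$ and $\U=U(\n)$; both are graded by dimension vectors. A real root $\beta$ is indivisible, has multiplicity one, and has $(\beta,\beta)=2$. An imaginary root has $(\beta,\beta)\leq0$.

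The trace pairing identifies $T^*E_v$ with the representations of the double quiver. The zero fibre of the moment map $\mu$ consists of the modules over the preprojective algebra. Let $\Lambda_v\subseteq\mu^{-1}(0)$ be the set of nilpotent modules, i.e., those on which all $G_v$-invariant polynomials without constant term vanish. Nilpotent modules are closed under extensions and subquotients, and $\Lambda_v$ is Lagrangian \cite[\S12]{Lu}. For an open subset $\Lambda'\subseteq\Lambda_v$, let $Z(\Lambda')$ be the complex vector space with basis its irreducible components.

For a constructible complex $F$, let $\chi_F$ be its stalkwise Euler characteristic. The characteristic cycle of $F$ depends only on $\chi_F$, and the resulting map $cc$ from constructible functions to cycles is injective \cite[\S9.7]{KS1}. We choose signs so that perverse sheaves have effective cycles. The invariant constructible functions on the spaces $E_v$ carry the operations
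\[
(f*g)(x)=\int_{y\subseteq x}f(y)g(x/y)\,d\chi,\qquad(\Delta f)(x',x'')=f(x'\oplus x'').
\]
The next result is due to Schofield, Lusztig \cite{Lu}, and Kashiwara and Saito \cite{KSa}. A full account, with different sign conventions, is in \cite[Theorems 1.3 and 1.6]{He2}.

\begin{thm}\label{hall}
The functions $1_i$ on the points $E_{\alpha_i}$ generate an algebra isomorphic to $\U$, on which $\Delta$ is the usual coproduct. The map $cc$ is an isomorphism $\U_v\to Z(\Lambda_v)$.
\end{thm}

We identify $\U_v$ with $Z(\Lambda_v)$ from now on. Note that any constructible function whose cycle is supported on $\Lambda_v$ lies in $\U_v$.

\subsection{Twisted Sheaves}

Fix $\lambda\in\C^I$. Let $\Loc_\lambda$ be the rank one local system on $G_v$ attached to the multivalued function $\prod\det(g_i)^{\lambda_i}$. It depends only on $\lambda$ modulo $\Z^I$. Let $act:G_v\times E_v\to E_v$ be the action. Consider the following conditions on a constructible complex $F$ on $E_v$:
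\begin{equation}\label{cond}
act^*F\cong\Loc_\lambda\boxtimes F,\qquad\Sing(F)\subseteq\Lambda_v.
\end{equation}
Both conditions pass to perverse cohomology sheaves and their subquotients. For the first, one uses that pullback along a smooth map with connected fibres is, up to shift, exact and fully faithful on perverse sheaves, with image closed under subquotients \cite[\S4.2]{BBD}.

Let $\Pv_\lambda(v)$ be the category of perverse sheaves satisfying \eqref{cond}. Let $\K_v\subseteq\U_v$ be the span of their functions $\chi_F$, and put $\K=\bigoplus\K_v$. Then $\chi_F\in\K_v$ for every complex satisfying \eqref{cond}. The scalars in $G_v$ act trivially on $E_v$, so
\begin{equation}\label{integral}
\K_v=0\quad\text{unless}\quad\lambda\cdot v\in\Z.
\end{equation}

For the next two lemmas, fix a decomposition $V=V'\oplus V''$ of graded vector spaces, of dimensions $v=v'+v''$. Let $\gamma(t)\in G_v$ act by $t$ on $V'$ and by $1$ on $V''$. Then $E_v=E^0\oplus E^+\oplus E^-$, with $\gamma$-weights $0,1,-1$, and $E^0=E_{v'}\times E_{v''}$. The subspace $E_P=E^0\oplus E^+$ consists of the representations preserving $V'$. Let $P\subseteq G_v$ be the stabilizer of $V'$, and $\kappa:E_P\to E^0$ the projection. The first lemma is the twisted form of a computation in \cite[\S13]{Lu}.

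\begin{lem}\label{ind}
We have $\K_{v'}*\K_{v''}\subseteq\K_v$. For any $f\in\U_{v'}$ and $g\in\U_{v''}$, every point in the support of $cc(f*g)$ has a submodule of dimension $v'$.
\end{lem}

\begin{proof}
Take $F'\in\Pv_\lambda(v')$ and $F''\in\Pv_\lambda(v'')$, and put $T=\kappa^*(F'\boxtimes F'')$. The shifted perverse sheaf $\Loc_\lambda\boxtimes T$ on $G_v\times E_P$ is equivariant for the action $p(g,y)=(gp^{-1},py)$ of the connected group $P$, since the two twists cancel. So it descends to $G_v\times^PE_P$. Let $F$ be its direct image under the proper map to $E_v$. Then $act^*F\cong\Loc_\lambda\boxtimes F$ and $\chi_F=\chi_{F'}*\chi_{F''}$.

Let $(x,\xi)\in\Sing(F)$, and apply \cite[5.4.4, 5.4.5]{KS1}. After translating by $G_v$, we have $x\in E_P$, and the pullback of $\xi$ to $G_v\times E_P$ at $(1,x)$ lies in $\Sing(\Loc_\lambda\boxtimes T)$. Its component along $G_v$ vanishes, so $\mu(x,\xi)=0$. Its component along $E_P$ is the pullback of a covector $\xi^0$ with $(\kappa(x),\xi^0)\in\Lambda_{v'}\times\Lambda_{v''}$. In particular $\xi$ kills $E^+$, which says that $\xi$ preserves $V'$. So $(x,\xi)$ is an extension of a point of $\Lambda_{v''}$ by a point of $\Lambda_{v'}$, and is nilpotent. This proves the first claim. For $\lambda=0$ it shows that $\K=\U$, so the same computation gives the second.
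\end{proof}

\begin{lem}\label{res}
For $f\in\K_v$, the restriction of $\Delta f$ to $E_{v'}\times E_{v''}$ lies in $\K_{v'}\otimes\K_{v''}$.
\end{lem}

\begin{proof}
Take $F\in\Pv_\lambda(v)$, and put $F^0=R\kappa_!(F|_{E_P})$. The function $\chi_F$ is $\gamma$-invariant, and $\gamma$ acts freely on $E^+\setminus0$. Hence $\chi_{F^0}=\Delta\chi_F$. By base change, $F^0$ satisfies the first condition of \eqref{cond} for $G_{v'}\times G_{v''}$. We claim that
\begin{equation}\label{ssres}
\Sing(F^0)\subseteq\Lambda_{v'}\times\Lambda_{v''}.
\end{equation}

Let $p:E_v\to E^0$ be the projection. Choose Hermitian norms on $E^\pm$, and for $l\geq1$ put
\[
S_l=\{|x^+|<l,\ |x^-|\leq l^{-2}\},\qquad F_l=Rp_!(F\otimes\C_{S_l}).
\]
Let $u=x^+-x^-$ be the vector field generating $\gamma$. Since $\Sing(F)\subseteq\mu^{-1}(0)$, every covector in $\Sing(F)$ kills $u$. One boundary of $S_l$ is open and the other is closed. So a covector in $\Sing(\C_{S_l})$ has the form $\eta=a\,d|x^+|^2-b\,d|x^-|^2$ with $a,b\geq0$, where $a$ and $b$ can be nonzero only on the corresponding boundaries. Thus $\eta(u)>0$ unless $\eta=0$.

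By \cite[5.4.14]{KS1}, it follows that $\Sing(F\otimes\C_{S_l})\subseteq\Sing(F)+\Sing(\C_{S_l})$. If a sum $\xi+\eta$ of such covectors kills $E^+\oplus E^-$, then it kills $u$, and so $\eta=0$. The map $p$ is proper on $\overline{S_l}$. By \cite[5.4.4]{KS1}, each $(x^0,\xi^0)\in\Sing(F_l)$ therefore satisfies
\[
(x^0+x^++x^-,\xi^0)\in\Lambda_v\quad\text{for some }|x^+|\leq l,\ |x^-|\leq l^{-2},
\]
where $\xi^0$ is extended by zero. Acting by $\gamma(l^{-3/2})$, we may arrange instead that $|x^\pm|\leq l^{-1/2}$. Let $\Sigma_l$ be the set of all $(x^0,\xi^0)$ with this last property. The $\Sigma_l$ are closed and decreasing, and their intersection is $\Lambda_{v'}\times\Lambda_{v''}$.

The sheaves $\C_{S_l}$ form a direct system with limit $\C_{E_P}$. So for any $l_0$, the complex $F^0$ is the cone of an endomorphism of $\bigoplus_{l\geq l_0}F_l$. The singular support of a direct sum lies in the closure of the union of the singular supports \cite[Exercise V.7]{KS1}. Hence $\Sing(F^0)\subseteq\Sigma_{l_0}$ for all $l_0$, which proves \eqref{ssres}.

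By \eqref{ssres} and \cite[6.4.4]{KS1}, the restriction of $F^0$ to any slice $E_{v'}\times\{x''\}$ satisfies \eqref{cond}. So $\Delta\chi_F(\cdot,x'')\in\K_{v'}$ for all $x''$. The same holds in the other variable, and the lemma follows.
\end{proof}

Thus $\K$ is a connected graded sub-bialgebra of $\U$. The Milnor-Moore theorem gives the

\begin{cor}\label{hopf}
We have $\K=U(\kk)$, where $\kk$ is the graded Lie algebra $\K\cap\n$.
\end{cor}

\section{Stability}

Let $\theta\in\Z^I$ with $\theta\cdot v=0$. A representation of dimension $v$ of the double quiver is $\theta$-semistable if $\theta\cdot\dim y\leq0$ for all its subrepresentations $y$. By King's theorem \cite{Ki}, this holds if and only if some semi-invariant polynomial of weight $k\theta$, $k>0$, is nonzero on it; we identify $\theta$ with a character of $G_v$ accordingly. We call $\theta$ \emph{generic for $v$} if $\theta\cdot u\neq0$ whenever $0<u<v$ is not proportional to $v$. Such $\theta$ always exist.

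Let $\Lambda^\theta_v\subseteq\Lambda_v$ be the semistable locus, and let
\[
r_\theta:\U_v\to Z(\Lambda_v^\theta)
\]
be the restriction of cycles. Write $\n_>$, $\n_0$, $\n_\leq$ for the sums of the root spaces on which $\theta$ is positive, zero, nonpositive. We use the same notation for $\kk$. The counting argument in the next proof is adapted from \cite[\S4]{BKT}.

\begin{prop}\label{hn}
The map $r_\theta$ kills $(\n_>\U)_v$, and restricts to an isomorphism $U(\n_0)_v\to Z(\Lambda^\theta_v)$. Consequently
\[
\K_v\cap\ker r_\theta=(\kk_>\K)_v,\qquad r_\theta(\K_v)\cong U(\kk_0)_v.
\]
\end{prop}

\begin{proof}
Let $\mathcal T$ be the class of nilpotent modules all of whose nonzero quotients have $\theta>0$. Let $\mathcal R$ be the class of those all of whose submodules have $\theta\leq0$. These are open conditions, and $\Hom(\mathcal T,\mathcal R)=0$. Every nilpotent module has a submodule in $\mathcal T$ with quotient in $\mathcal R$: take a minimal submodule among those maximizing $\theta$. For any dimension vector $u$, let $t_u$ and $s_u$ be the numbers of components of $\Lambda_u\cap\mathcal T$ and $\Lambda_u\cap\mathcal R$.

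By Lemma \ref{ind}, the surjection $\U_u\to Z(\Lambda_u\cap\mathcal R)$ kills $\n_>\U$, and the surjection $\U_u\to Z(\Lambda_u\cap\mathcal T)$ kills $\U\n_\leq$. So the PBW theorem gives
\begin{equation}\label{upper}
s_u\leq\dim U(\n_\leq)_u,\qquad t_u\leq\dim U(\n_>)_u.
\end{equation}

Fix $y'\in\Lambda_{v'}\cap\mathcal T$ and $y''\in\Lambda_{v''}\cap\mathcal R$. The block triangular points of $\Lambda_v$ with submodule $y'$ and quotient $y''$ form the kernel of a linear map to $\bigoplus_i\Hom(V_i'',V_i')$, namely the off-diagonal block of $\mu$. Up to signs, the transpose of this map is $\phi\mapsto\phi y'-y''\phi$, whose kernel is $\Hom(y',y'')=0$. So these points form a vector bundle over $(\Lambda_{v'}\cap\mathcal T)\times(\Lambda_{v''}\cap\mathcal R)$, which has $t_{v'}s_{v''}$ components. The $G_v$-translates of these bundles cover $\Lambda_v$, and $G_v$ is connected. By Theorem \ref{hall} and \eqref{upper},
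\[
\dim\U_v\leq\sum_{v'+v''=v}t_{v'}s_{v''}\leq\sum_{v'+v''=v}\dim U(\n_>)_{v'}\dim U(\n_\leq)_{v''}=\dim\U_v.
\]
So equality holds term by term. The term $v'=0$ gives $s_v=\dim U(\n_\leq)_v$. Since $\theta\cdot v=0$, we have $U(\n_\leq)_v=U(\n_0)_v$ and $\Lambda_v\cap\mathcal R=\Lambda_v^\theta$. The first assertion now follows from $\U_v=(\n_>\U)_v\oplus U(\n_0)_v$. The second follows from the analogous decomposition $\K_v=(\kk_>\K)_v\oplus U(\kk_0)_v$.
\end{proof}

If $v$ is indivisible and $\theta$ is generic for $v$, then $U(\n_0)_v=\n_v$ and $U(\kk_0)_v=\kk_v$. In this case we obtain
\begin{equation}\label{indiv}
Z(\Lambda_v^\theta)\cong\n_v,\qquad r_\theta(\K_v)\cong\kk_v.
\end{equation}

\section{Admissible Modules}

\subsection{Multiplicities}

Write $E=E_v$, $G=G_v$, $\g=\operatorname{Lie}G$, and let $D$ be the Weyl algebra of $E$. For $\xi\in\g$ let $\xi_E\in D$ be the corresponding vector field. Let $\M_\lambda(v)$ be the category of finitely generated $D$-modules with a compatible rational $G$-action whose derivative is $\xi\mapsto\xi_E-\lambda(\xi)$. Since $G$ is connected, this is a full subcategory of $D$-modules, closed under subquotients. It is the $D$-module form of the first condition in \eqref{cond}; we fix the sign in $\Loc_\lambda$ so that the two correspond.

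Unless otherwise stated, $\gr M$, $\Sing(M)$ and $cc(M)$ refer to a $G$-stable good filtration for the Bernstein filtration of $D$. We have $\Sing(M)\subseteq\mu^{-1}(0)$. For an irreducible representation $\tau$ of $G$, let $M_\tau$ be the isotypic component. We call $M$ \emph{admissible} if every $M_\tau$ is finite dimensional.

\begin{lem}\label{adm}
A module $M\in\M_\lambda(v)$ is admissible if and only if $\Sing(M)\subseteq\Lambda_v$. The cycles of the simple admissible modules span $\K_v$.
\end{lem}

\begin{proof}
Each $(\gr M)_\tau$ is a finitely generated graded module over $\C[T^*E]^G$, and finitely many of them generate $\gr M$. So all of them are finite dimensional if and only if the invariants of positive degree act nilpotently on $\gr M$. This is the first claim. The same argument shows that $M$ is admissible if its singular support for the order filtration lies in $\Lambda_v$.

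If $M$ is admissible, the Euler vector field acts locally finitely, since it commutes with $G$. Taking integer parts of the real parts of its eigenvalues gives a grading $M=\bigoplus M^j$. Let $F_\bullet$ be a good order filtration by graded subspaces. Then $B_k=\sum_{j+2l\leq k}F_lM^j$ is a good Bernstein filtration, with the same associated graded $\C[T^*E]$-module. So the two notions of cycle agree, and $M$ is holonomic, of finite length. Its de Rham complex lies in $\Pv_\lambda(v)$ and has the same cycle. Conversely, by the Riemann-Hilbert correspondence each object of $\Pv_\lambda(v)$ comes from a regular holonomic module in $\M_\lambda(v)$, which is admissible by the first paragraph.
\end{proof}

Every homogeneous semi-invariant $f\in\C[T^*E]$ has a lift $\tilde f\in D$ of the same weight, with symbol $f$. We shall repeatedly use the following observation, for $0\neq b\in D$ and $m\in M$:
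\begin{equation}\label{symbol}
\text{if }bm=0,\text{ then the symbol of }b\text{ vanishes on }\Sing(Dm).
\end{equation}
Indeed, $Dm$ is a quotient of $D/Db$.

\begin{lem}\label{lift}
Let $N\in\M_\lambda(v)$, and suppose that every $\theta$-semistable point of $\Sing(N)$ is nilpotent. Let $N_0$ be the largest submodule whose singular support has no $\theta$-semistable point. Then $M=N/N_0$ is admissible.
\end{lem}

\begin{proof}
Choose homogeneous semi-invariants $f_1,\dots,f_r$ of a common weight $k\theta$ which cut out the unstable locus. Let $B_l$ be the space of semi-invariants of weight $lk\theta$, and $B=\bigoplus_{l\geq0}B_l$. Fix $\tau$, and write $\tau+lk\theta$ for its twist by that character. By Hilbert's finiteness theorem, $B$ is finitely generated, and $\bigoplus_{l\geq0}(\gr M)_{\tau+lk\theta}$ is a finitely generated $B$-module.

Let $\mathfrak m\subset B_0$ be the ideal of invariants without constant term. By hypothesis $\mathfrak mB_{>0}$ vanishes on $\Sing(M)$, so $\mathfrak m^eB_{>0}^e$ kills $\gr M$ for some $e$. For $l\gg0$, the component of index $l$ of our $B$-module lies in its product with $B_{>0}^e$, and so is killed by $\mathfrak m^e$. Hence $M_{\tau+lk\theta}$ is finite dimensional for $l\gg0$.

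The map $M_\tau\to M_{\tau+lk\theta}^{\oplus r}$ given by $m\mapsto(\tilde f_j^{\,l}m)_j$ is injective. Indeed, by \eqref{symbol} an element of the kernel generates a submodule with unstable support, and $M$ has no such nonzero submodule. So $M_\tau$ is finite dimensional.
\end{proof}

\subsection{Opposite Stability Conditions}

We come to the key step. Its first part is modelled on a familiar argument for weight modules on which two opposite root vectors act injectively (cf. \cite{Ma}).

\begin{prop}\label{key}
Suppose that $v\neq0$, that $(v,v)\leq0$, and that $\theta$ is generic for $v$. If $M$ is a simple admissible module, then $\Sing(M)$ cannot contain both a $\theta$-semistable point and a $(-\theta)$-semistable point.
\end{prop}

\begin{proof}
Suppose that it does, and put $S=\Sing(M)$. There are homogeneous semi-invariants $f$ and $g$, of weights $k\theta$ and $-k\theta$, neither of which vanishes identically on $S$. Since $M$ is simple, \eqref{symbol} shows that $\tilde f$ and $\tilde g$ act injectively. The isotypic components are finite dimensional, so $\tilde f:M_\tau\to M_{\tau+k\theta}$ is bijective for every $\tau$.

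Let $u$ be a homogeneous semi-invariant of weight $jk\theta$, $j\geq0$. The operator $\tilde f^{-j}\tilde u$ has an eigenvalue $c$ on some nonzero $M_\tau$. Then $\tilde u-c\tilde f^j$ has a kernel, so it is zero or its symbol vanishes on $S$. There are three cases.
\begin{itemize}
\item If $c=0$ or $\deg u>\deg f^j$, then $u$ vanishes on $S$.
\item If $c\neq0$ and $\deg u=\deg f^j$, then $u-cf^j$ vanishes on $S$.
\item If $c\neq0$ and $\deg u<\deg f^j$, then the symbol is $-cf^j$, which is impossible.
\end{itemize}
Let $O\subseteq T^*E$ be the affine open set $f\neq0$. Its invariant functions are spanned by the quotients $u/f^j$. We have shown that they are all constant on $S\cap O$. Since $S$ is Lagrangian, the Poisson bracket of any two of them vanishes on $S\cap O$.

Choose a closed orbit $Gx\subseteq S\cap O$. By \cite{Ki}, $x=\bigoplus_jx_j^{\oplus m_j}$, where the $x_j$ are pairwise non-isomorphic and $\theta$-stable. The stabilizer of $x$ is $H=\prod GL(m_j)$. Let $\mathcal I\subset\C[O]$ be the ideal of $Gx$. Since $G$ is reductive, $\mathcal I^G$ surjects onto $(\mathcal I/\mathcal I^2)^G$, which is the space of $H$-fixed conormal vectors to $Gx$ at $x$. So the Hamiltonian vectors at $x$ of the invariant functions fill out $((\g x)^\perp)^H$. By the previous paragraph, this subspace of the symplectic space $(T^*E)^H$ is isotropic. It has codimension $\dim(\g x)^H$, so
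\[
\dim(T^*E)^H\leq2\dim(\g x)^H.
\]
Put $d_j=\dim x_j$. Then $\dim(T^*E)^H=2\sum\dim E_{d_j}$, and $\dim(\g x)^H=\sum(\dim G_{d_j}-1)$. The inequality becomes
\[
\sum_j\big(2-(d_j,d_j)\big)\leq0.
\]
But $\theta\cdot d_j=0$ and $\theta$ is generic, so each $d_j$ is proportional to $v$. Hence $(d_j,d_j)\leq0$ for all $j$, a contradiction.
\end{proof}

\section{The Image Of The Cycle Map}

\subsection{The Unframed Case}

Let $\n_\lambda\subseteq\n$ be the subalgebra generated by the root spaces of the positive real roots $\beta$ with $\lambda\cdot\beta\in\Z$.

\begin{thm}\label{unframed}
For every finite quiver without loops and every $\lambda$, we have $\K=U(\n_\lambda)$.
\end{thm}

\begin{proof}
By Corollary \ref{hopf} we must show that $\kk=\n_\lambda$. We first prove $\kk_v\subseteq\n_\lambda$ by induction on $\sum v_i$. Suppose $\kk_v\neq0$. Then $v$ is a root, and $\lambda\cdot v\in\Z$ by \eqref{integral}. If $v$ is real we are done.

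If $v$ is imaginary, choose $\theta$ generic for $v$. By Lemma \ref{adm} and Proposition \ref{key}, $\K_v$ is spanned by cycles which are killed either by $r_\theta$ or by $r_{-\theta}$. Let $\K_+$ be the augmentation ideal of $\K$. By Proposition \ref{hn}, the kernel of $r_\theta$ on $\K_v$ is $(\kk_>\K)_v$. This lies in $\K_+^2$, because $\theta\cdot v=0$. The same applies to $-\theta$, so $\K_v\subseteq\K_+^2$. Since $\K_+/\K_+^2=\kk/[\kk,\kk]$, we get $\kk_v\subseteq[\kk,\kk]$, and the induction hypothesis applies.

For the opposite inclusion, let $v$ be a real root with $\lambda\cdot v\in\Z$. We must show that $\kk_v\neq0$. As $v$ is indivisible, we may change $\lambda$ by an element of $\Z^I$ and assume $\lambda\cdot v=0$. Choose $\theta$ generic for $v$, and let $S$ be the $\theta$-semistable locus in $\mu^{-1}(0)$. It is nonempty by \eqref{indiv}. Its points are stable, so $\bar G=G/\C^*$ acts freely on $S$, and the moment map of $\bar G$ is a submersion along $S$. Thus
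\[
\dim S=2\dim E-\dim\bar G=\dim\bar G,
\]
and every orbit in $S$ is open. Such an orbit is preserved by dilations, so it is nilpotent.

Now put $N=D/D\{\xi_E-\lambda(\xi):\xi\in\g\}$, an object of $\M_\lambda(v)$. It is the zeroth homology of the Chevalley-Eilenberg complex of $\operatorname{Lie}\bar G$ with coefficients in $D$. The associated graded of this complex is the Koszul complex of the moment map, which has no higher homology along $S$. So $\gr N$ agrees with the structure sheaf of $\mu^{-1}(0)$ along $S$. Lemma \ref{lift} now gives an admissible module whose singular support contains $S$. Hence $r_\theta(\K_v)\neq0$, and $\kk_v\neq0$ by \eqref{indiv}.
\end{proof}

\subsection{Quiver Varieties}

We now fix a framing $w$, and use the conventions of \cite{BL1}. Put
\[
R=E_v\oplus\bigoplus_i\Hom(\C^{v_i},\C^{w_i}).
\]
Let $\theta$ be such that $G_v$ acts freely on the semistable locus of $\mu^{-1}(0)\subseteq T^*R$. The quotient is the quiver variety $X$. The sheaf $\A=\A^\theta_\lambda(v)$ is the quantum Hamiltonian reduction of $D(R)$ by the elements $\xi_R-\lambda(\xi)$. We shall use two known results.

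(Q1) (\cite[\S2]{BL1}, \cite[\S5]{BPW}) Hamiltonian reduction is an exact functor $\pi$ from finitely generated $(G_v,\lambda)$-equivariant $D(R)$-modules to coherent $\A$-modules. It identifies the target with the quotient by the modules with unstable singular support. The sheaf $\gr\pi(N)$ is the descent of the restriction of $\gr N$ to the semistable locus.

(Q2) (The lower bound of \cite{BL1}) For every $Q$ and $\lambda$, the image of $cc$ contains $L^\af_\omega[\nu]$.

\begin{proof}[Proof of Theorem \ref{main}b)]
By part a) and (Q2), it is enough to show that the image of $cc$ has dimension at most $\dim L_\omega^\af[\nu]$.

Following Crawley-Boevey \cite{CB}, let $\hat Q$ be obtained from $Q$ by adding a vertex $\infty$ and $w_i$ arrows from $i$ to $\infty$. Put
\[
\hat v=(v,1),\qquad\hat\lambda=(\lambda,-\lambda\cdot v),\qquad\hat\theta=(\theta,-\theta\cdot v).
\]
Then $R=E_{\hat v}$, and $G_{\hat v}$ is the product of $G_v$ with the scalars, which act trivially. So the source of $\pi$ is $\M_{\hat\lambda}(\hat v)$. There are no strictly semistable points in $\mu^{-1}(0)$, so we may perturb and rescale $\theta$, without changing $X$, to make $\hat\theta$ generic for $\hat v$. We have $\B=\Lambda^{\hat\theta}_{\hat v}/G_v$, and hence $H_{top}(\B)=Z(\Lambda_{\hat v}^{\hat\theta})$.

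By (Q1) and Lemma \ref{lift}, the objects of $mod_\B(\A)$ are exactly the reductions of the admissible modules. By Lemma \ref{adm}, the image of $cc$ is therefore $r_{\hat\theta}(\K_{\hat v})$, where $\K$ is formed for $\hat Q$ and $\hat\lambda$. Let $\hat\n$ be the positive part of $\g(\hat Q)$. Since $\hat v$ is indivisible, \eqref{indiv} and Theorem \ref{unframed} show that this image is isomorphic to $(\hat\n_{\hat\lambda})_{\hat v}$.

It remains to compare this space with $L_\omega^\af$. Under the adjoint action of the Chevalley generators of $\g(Q)$, the space $\bigoplus_u\hat\n_{(u,1)}$ is an integrable module generated by the vector $e_\infty$, of lowest weight $-\omega$. After twisting by the Chevalley involution it is $L_\omega$ \cite[Corollary 10.4]{Ka}. Under this identification $\hat\n_{(u,1)}=L_\omega[\omega-u]$, and $\n_\lambda$ acts through $\af$. We have
\[
((u,1),(u,1))=2+(u,u)-2w\cdot u=2+|\omega-u|^2-|\omega|^2.
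\]
By \cite[Proposition 11.4]{Ka}, a root $(u,1)$ is therefore real exactly when the weight $\omega-u$ is extremal.

The space $(\hat\n_{\hat\lambda})_{\hat v}$ is spanned by iterated brackets of real root vectors. In each bracket, exactly one vector has degree of the form $(u,1)$, and the others lie in $\n_\lambda$. By the Jacobi identity, such a bracket lies in the $\n_\lambda$-submodule generated by $\hat\n_{(u,1)}$. So $(\hat\n_{\hat\lambda})_{\hat v}$ embeds into $L_\omega^\af[\nu]$, as required.
\end{proof}

\section{Application To Lusztig's Sheaves}

Combining the two halves of the paper, we can count the simple twisted sheaves with nilpotent singular support.

\begin{thm}\label{sheaves}
Let $Q$ be a finite quiver without loops. The cycles of the simple admissible modules in $\M_\lambda(v)$ form a basis of $U(\n_\lambda)_v$. All of these modules are regular holonomic, so $\Pv_\lambda(v)$ has exactly $\dim U(\n_\lambda)_v$ simple objects.
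\end{thm}

\begin{proof}
The cycles span by Lemma \ref{adm} and Theorem \ref{unframed}. To see that they are independent, take the framing $w=v$ and $\theta=(1,\dots,1)$. Pull a simple admissible module $M$ back along $R\to E_v$. The result is a simple module $\tilde M$, whose cycle is the product of $cc(M)$ with the zero section in the framing directions. A point whose framing maps are injective has no nonzero submodule supported on $I$, and so is semistable. Thus every component of $\Sing(\tilde M)$ meets the semistable locus. By (Q1), the $\pi(\tilde M)$ are pairwise non-isomorphic simple objects of $mod_\B(\A)$. Their cycles are independent by Theorem \ref{main}a), and hence so are the $cc(M)$.

By the proof of Lemma \ref{adm}, the cycles of the regular simple admissible modules already span $\K_v$. By independence, there can be no others.
\end{proof}

Take $\lambda=0$. The perverse sheaves which define Lusztig's canonical basis are $\dim\U_v$ distinct simple objects of $\Pv_0(v)$, so by Theorem \ref{sheaves} they are all of them. This is the microlocal characterization conjectured in \cite[\S13]{Lu}. It was proved for affine quivers by Hennecart \cite{He1}, and a general proof is announced in \cite{FLX}. Theorem \ref{sheaves} extends it to an arbitrary twist.

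\end{document}
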